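\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\nuke}{\mathcal{N}}
\newcommand{\arr}{\longrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}
\title{An unrecognizable expanding map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an expanding self-covering $f_0$ of the Menger curve such
that no algorithm decides whether a given expanding self-covering of
the Menger curve, of the same degree, is topologically conjugate to
$f_0$. The maps are given by finite automata generating their iterated
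monodromy groups. It follows that the isomorphism problem for the
finitely presented groups $\V_f$ associated with expanding maps is
unsolvable. This answers a question of V.~Nekrashevych.
\end{abstract}

\tableofcontents

\section{Introduction}

An expanding self-covering of a compact path connected metric space is
determined by a finite automaton generating its iterated monodromy
group. Two such maps are topologically conjugate precisely when these
groups are equivalent as self-similar groups, see~\cite{nek:book}.
V.~Nekrashevych went further in~\cite{nek:fp}. He attached to every
such map $f$ a finitely presented group $\V_f$ whose abstract
isomorphism class is already a complete invariant of $f$. He then
asked whether this classification is effective: is there an algorithm
for topological conjugacy of expanding maps or, equivalently, for
isomorphism of the groups $\V_f$?

The classical cases suggest a positive answer. Conjugacy of one-sided
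shifts of finite type is decidable~\cite{williams}. For expanding maps
of tori the question is one about conjugacy of integer matrices, which
is also decidable~\cite{grunewaldsegal}. Combinatorial equivalence of
post-critically finite branched coverings of the sphere is
decidable~\cite{bartholdidudko}, see also~\cite{rsy}. The isomorphism
problem for Gromov hyperbolic groups, the group-theoretic counterparts
of expanding maps, is solvable too~\cite{sela,dahmaniguirardel}.

We show that the answer is negative, even when the space, the degree,
and one of the two maps are fixed. Recall that a set of integers is
\emph{$\Sigma_1$-complete} if it is recursively enumerable and the
halting problem is many-one reducible to it.

\begin{theorem}
\label{th:main}
There exists a sequence $f_0, f_1, f_2, \ldots$ of expanding
self-coverings of the Menger curve, all of the same degree, with the
following properties.
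\begin{enumerate}
\item A finite automaton generating the iterated monodromy group of
$f_n$, and the nucleus of this group, can be computed from $n$.
\item The set of numbers $n$ such that $f_n$ is topologically
conjugate to $f_0$ is $\Sigma_1$-complete. In particular, it is not
recursive.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:groups}
Finite presentations of the groups $\V_{f_n}$ can be computed from
$n$, and no algorithm decides whether $\V_{f_n}$ is isomorphic to
$\V_{f_0}$. The same is true for their simple commutator subgroups
$\V_{f_n}'$.
\end{corollary}

Conjugacy of expanding maps is recursively enumerable
(Proposition~\ref{pr:re}), so the theorem gives the exact complexity
of the problem. The difference between the maps $f_n$ is invisible on
any finite level of the tree of preimages: the closures of their
iterated monodromy groups are all conjugate
(Proposition~\ref{pr:profinite}).

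The proof goes as follows. Suppose that a map wraps each of two loops
$a$ and $e$ three times around itself. If $e$ crosses the preimages of
$a$ in a suitable way, then the ``Dehn twist'' $e\mapsto ea^3$ is
compatible with the dynamics. We arrange that one component of the
preimage of $a\cup e$ runs along an auxiliary expanding system with
iterated monodromy group $\overline Q$. Its position depends on a
parameter $c\in\overline Q$, and the twist replaces $c$ by
$g^{-3}cg^3$ for a fixed element $g$. We construct $\overline Q$ so
that one orbit of this conjugation encodes the computations of a
universal machine. Finally, we find an invariant of topological
conjugacy which excludes all conjugacies when the machine does not
halt.

The closest earlier results concern individual elements of automaton
groups. Their conjugacy problem can be unsolvable~\cite{sunicventura},
and so can their order problem~\cite{gillibert,bartholdimitrofanov}.
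L.~Bartholdi and I.~Mitrofanov~\cite{bartholdimitrofanov} showed that
the order of an element and the size of an orbit are uncomputable even
in contracting groups. We borrow from them the idea of storing the
memory of a machine in the exponent of a generator, and our
contraction criterion is close in spirit to theirs. Their theorems are
not used, since we need undecidability of membership in one fixed
orbit. Our twist is modeled on the multi-twists commuting with
obstructed Thurston maps, see~\cite{bartholdidudko}. Topological
conjugacy is also known to be undecidable for cellular
automata~\cite{jalonenkari}, which act on Cantor sets and are not
expanding coverings in general.

It would be interesting to know whether conjugacy is decidable for
expanding self-coverings of planar Peano continua, and how small the
degree in Theorem~\ref{th:main} can be made.

Section~2 recalls the necessary facts on self-similar groups and gives
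conditions under which the limit space is the Menger curve. The group
$\overline Q$ is constructed in Section~3. In Section~4 we define the
maps, the twist, and the invariant. The results stated above are
deduced in Section~5.

\section{Recursions on free groups}

\subsection{Self-similar groups and expanding maps}

Let $S$ and $X$ be finite sets, and let $F$ be the free group with
basis $S$. A \emph{recursion} on $F$ over the alphabet $X$ is a list
of formulas
\[t\cdot y=t(y)\cdot t|_y,\qquad t\in S,\ y\in X,\]
where $y\mapsto t(y)$ is a permutation of $X$, and $t|_y\in F$. It
defines a left action of $F$ on the set $X\cdot F$ of formal products
$y\cdot h$, commuting with the natural right action. The set $X\cdot
F$ with these two actions is the \emph{biset} of the recursion.

We write $h\cdot y=h(y)\cdot h|_y$ for all $h\in F$. The rules
\[h(yv)=h(y)\,h|_y(v),\qquad h|_{yv}=(h|_y)|_v\]
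define an action of $F$ on the tree $X^*$ of finite words and on its
boundary $X^\omega$, and define the \emph{sections} $h|_v$. The image
$G$ of $F$ in the automorphism group of $X^*$ is the \emph{faithful
quotient}. It is a self-similar group with the biset $X\cdot G$.

Two self-similar groups are \emph{equivalent} if there is an
isomorphism of the groups and a bijection of their bisets intertwining
both actions. The actions of equivalent groups on the trees are
conjugate. We may rewrite a recursion using another free basis of $F$,
and using elements $y\cdot h_y$ in place of the letters $y$. This does
not change the biset, so the new faithful quotient is equivalent to
the old one.

A recursion is \emph{contracting} if there is a finite set
$\nuke\subset F$ such that for every $h\in F$ we have $h|_v\in\nuke$
for all long enough words $v$. The smallest such set is the
\emph{nucleus}. The same definitions apply to $G$, which is
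contracting if the recursion is. The group $G$ is \emph{regular} if
for every $h\in G$ there is $n$ such that $h|_v=1$ for all $v\in X^n$
fixed by $h$. It is \emph{self-replicating} if its left action on the
biset is transitive.

Suppose that $G$ is contracting. The \emph{limit space} $\J_G$ is the
quotient of the space $X^{-\omega}$ of left-infinite sequences in
which $\ldots y_2y_1$ and $\ldots z_2z_1$ are identified if
$h_n(y_n\ldots y_1)=z_n\ldots z_1$ for some sequence $h_n\in G$ taking
finitely many values. Erasing the last letter induces a map
$f_G:\J_G\arr\J_G$. We denote by $\V_G$ the group of homeomorphisms of
$X^\omega$ that are locally of the form $v\xi\mapsto v'h(\xi)$, where
$v, v'\in X^*$ and $h\in G$.

The next theorem collects results of~\cite[Chapters~3
and~5]{nek:book} and~\cite[Subsection~6.1, Theorems~5.9
and~7.1]{nek:fp}.

\begin{theorem}
\label{th:known}
Let $G$ be a finitely generated contracting regular self-replicating
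group over $X$. Then $\J_G$ is a compact, connected, and locally
connected metrizable space, and $f_G$ is an expanding self-covering of
degree $|X|$. Its iterated monodromy group is equivalent to $G$, and
the group $\V_{f_G}\cong\V_G$ is finitely presented. For two such
groups $G_1, G_2$ the following conditions are equivalent.
\begin{enumerate}
\item The maps $f_{G_1}$ and $f_{G_2}$ are topologically conjugate.
\item The self-similar groups $G_1$ and $G_2$ are equivalent.
\item The groups $\V_{G_1}$ and $\V_{G_2}$ are isomorphic.
\end{enumerate}
\end{theorem}

\subsection{Forest recursions}

The \emph{graph} of a recursion has the set of vertices $X$. For all
$t\in S$ and $y\in X$ it has an arrow from $y$ to $t(y)$ of
\emph{type} $t$ with \emph{label} $t|_y$. An arrow is \emph{blank} if
its label is $1$.

Reading a group word $h$ from right to left, we get a path from $y$ to
$h(y)$, in which inverse letters pass the arrows backwards. The
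section $h|_y$ is the product of the labels along this path, inverted
for the arrows passed backwards. Reduced words give paths without
backtracking.

\begin{defi}
Assign to every $t\in S$ a positive integer \emph{weight} $\|t\|$, and
let $\|h\|$ be the total weight of the letters of the reduced word
$h$. An arrow of type $t$ is \emph{tight} if its label has weight
$\|t\|$. We say that a recursion is a \emph{forest recursion} if the
weights can be chosen so that $\|t|_y\|\le\|t\|$ for all $t, y$, and
the tight arrows form an unoriented graph without cycles. (Loops and
pairs of parallel edges count as cycles.)
\end{defi}

For a forest recursion we have
\begin{equation}
\label{eq:weight}
\|h|_y\|\le\|h\|,
\end{equation}
and the inequality is strict unless the path of the reduced word $h$
starting at $y$ consists of tight arrows.

\begin{lemma}
\label{lem:forest}
A forest recursion is contracting, and its nucleus is contained in the
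set of elements of weight less than $|X|\max_{t\in S}\|t\|$. Its
faithful quotient is regular.
\end{lemma}

\begin{proof}
A non-backtracking path of tight arrows has fewer than $|X|$ edges.
Hence~\eqref{eq:weight} is strict whenever $\|h\|\ge |X|\max\|t\|$,
which proves the first statement. If $h\ne 1$ and $h(y)=y$, then the
path of $h$ is closed, so it does not lie in a forest, and
\eqref{eq:weight} is strict again. Consequently, $h|_v=1$ for every
word $v$ of length at least $\|h\|$ fixed by $h$.
\end{proof}

\subsection{The Menger curve}

We will use two more known facts. If $G$ is the faithful quotient of a
contracting recursion on a finitely generated free group, then
$\dim\J_G\le 1$, see~\cite[Theorem~4.4]{nek:dim}. A one-dimensional
compact, connected, and locally connected metric space is homeomorphic
to the Menger curve if any two paths in it can be uniformly
approximated by paths with disjoint images,
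see~\cite{anderson,bestvina}.

\begin{proposition}
\label{pr:menger}
Let $G$ be the faithful quotient of a forest recursion with nucleus
$\nuke$. Suppose that $X$ is connected by blank arrows, and that there
are subsets $Z_1, Z_2\subset X$ with the following properties.
\begin{enumerate}
\item Each $Z_i$ is connected by blank arrows with both ends in $Z_i$.
\item For each $i$, every $t\in S$ is the label of an arrow with both
ends in $Z_i$.
\item No element of $\nuke$ maps a letter of $Z_1$ to a letter of
$Z_2$.
\end{enumerate}
Then $G$ is self-replicating, and $\J_G$ is the Menger curve.
\end{proposition}

\begin{proof}
The blank arrows show that all elements $y\cdot 1$ of the biset belong
to one left orbit $O$. By~(2), the left orbit $O\cdot t$ meets $O$ for
every $t\in S$. So $O$ is invariant under the right action, and $G$ is
self-replicating. In view of Theorem~\ref{th:known} and the facts
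above, it remains to approximate paths by disjoint ones.

Let the \emph{tile} $T_v$ be the image of $X^{-\omega}v$ in $\J_G$. It
is the union of the tiles $T_{yv}$, $y\in X$. The maximal diameter
$\delta_n$ of the tiles $T_v$, $v\in X^n$, tends to zero. It follows
from the definitions of $\J_G$ and $\nuke$ that if $|v|=|v'|$ and
$T_v$ meets $T_{v'}$, then $v'=h(v)$ for some $h\in\nuke$.

On the other hand, $T_v$ meets $T_{t(v)}$ for every $t\in S$. Indeed,
by~(2) there are $t_j\in S$ and $y_j\in X$ such that $t_0=t$ and
$t_j|_{y_j}=t_{j-1}$ for all $j\ge 1$. Then the sequences $\ldots
y_2y_1v$ and $\ldots t_2(y_2)t_1(y_1)t(v)$ are identified. Therefore,
\begin{equation}
\label{eq:tiles}
T_{yv}\cap T_{y'h(v)}\ne\emptyset\quad\text{for every arrow $y\to y'$
with label $h$.}
\end{equation}

Let us show that the tiles are path connected. Suppose that $T_v$ is a
disjoint union of two closed sets. Then every sufficiently deep
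subtile of $T_v$ lies in one of them. If this holds for all tiles
$T_{yv'}$, $y\in X$, then it holds for $T_{v'}$, by~\eqref{eq:tiles}
applied to the blank arrows. By induction, it holds for $T_v$. Thus
every tile is a continuum, and is a finite union of arbitrarily small
continua. By the theorem of Sierpi\'nski it is locally connected,
hence path connected.

Fix $n$, and put $P_i(v)=\bigcup_{y\in Z_i}T_{yv}\subset T_v$ for
$v\in X^n$. These sets are path connected, by~(1)
and~\eqref{eq:tiles}. By~(2) and~\eqref{eq:tiles}, $P_i(v)$ meets
$P_i(t(v))$ for every $t\in S$. By~(3), the sets $P_i=\bigcup_{v\in
X^n}P_i(v)$, $i=1, 2$, are disjoint.

Let $\gamma$ be a path, and let $i\in\{1, 2\}$. Divide $\gamma$ by
points $\zeta_j$ into pieces of diameter less than $\delta_n$ and less
than the distance between any two disjoint tiles of level $n$. Choose
$v_j\in X^n$ with $\zeta_j\in T_{v_j}$, and choose $\xi_j\in
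P_i(v_j)$. The tiles $T_{v_j}$ and $T_{v_{j+1}}$ meet, so
$v_{j+1}=h(v_j)$ for some $h\in\nuke$. Let $L$ be the maximal word
length of an element of $\nuke$. Then $\xi_j$ and $\xi_{j+1}$ are
joined by a path inside a chain of at most $L+1$ sets $P_i(v)$. We get
a path in $P_i$ which is $(L+3)\delta_n$-close to $\gamma$. Doing this
with $i=1$ for one path and with $i=2$ for another, we get the
required approximations.
\end{proof}

\section{A non-recursive orbit}

\subsection{Queue machines}

A \emph{queue machine} has states $0, \ldots, m-1$, symbols $1,
\ldots, \kappa-1$, and an instruction $(q, \alpha)\mapsto(q', \beta)$
for every state $q$ and symbol $\alpha$. If it is in the state $q$ and
the queue begins with $\alpha$, then it removes this symbol, appends
the word $\beta$ to the end of the queue, and passes to the state
$q'$. It starts in the state $0$ with a non-empty input word in the
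queue, and stops when the queue is empty. It \emph{accepts} the input
if it stops in the state $0$.

It is well known that such machines are universal; the idea goes back
to E.~Post~\cite{post}. Keep in the queue a configuration of a Turing
machine followed by an end marker. One pass through the queue replaces
the configuration by the next one. If the Turing machine halts, the
last pass erases the queue and ends in the state $0$. Let us fix a
queue machine for which the set of accepted words is
$\Sigma_1$-complete.

Put $r=m\kappa$, and let $K\ge 1$ bound the lengths of the words
$\beta$. For a word $\gamma=\gamma_0\gamma_1\ldots$ over $\{0, \ldots,
\kappa-1\}$ write $[\gamma]=\sum_j\gamma_jr^j$. Define functions
$\sigma$ and $\phi$ on the numbers $i=\kappa q+\alpha\in\{0, \ldots,
r-1\}$, where $0\le\alpha<\kappa$, by
\[(\sigma(i), \phi(i))=\begin{cases}
(\kappa q, 0) & \text{if $\alpha=0$,}\\
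(\kappa q', [\beta]) & \text{if $\alpha\ne 0$ and $(q,
\alpha)\mapsto(q', \beta)$.}\end{cases}\]
Note that $\sigma(0)=\phi(0)=0$. For $n\in\N$ consider the sequence
given by $n_0=rn$ and
\begin{equation}
\label{eq:queue}
n_{l+1}=\lfloor n_l/r\rfloor+\sigma(i_l)+\phi(i_l)r^{Kl},
\end{equation}
where $i_l$ is the remainder of $n_l$ modulo $r$. Let $E$ be the set
of $n$ such that $n_l=0$ for some $l$.

\begin{lemma}
\label{lem:queue}
The set $E$ is $\Sigma_1$-complete. We have $n\in E$ if and only if
$i_l=0$ for all large $l$.
\end{lemma}

\begin{proof}
If $i_l=0$, then $n_{l+1}=n_l/r$. This gives the second statement. It
is clear that $E$ is recursively enumerable.

Say that the number $\kappa q+[\gamma]$ \emph{encodes} the
configuration with state $q$ whose queue is $\gamma$ with the zeros
erased. The number $0$ encodes only the empty queue in the state $0$.
Suppose that $n_l=\kappa q+[\alpha\gamma]$, where $\alpha$ is a single
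digit and $|\gamma|=Kl$. Then
\[n_{l+1}=\begin{cases}\kappa q+[\gamma] & \text{if $\alpha=0$,}\\
\kappa q'+[\gamma\beta] & \text{if $\alpha\ne 0$ and $(q,
\alpha)\mapsto(q', \beta)$.}\end{cases}\]
In both cases the new word can be padded on the right by zeros to
length $K(l+1)+1$, so the argument can be repeated. Thus, from the
moment $l$ on, the sequence follows the computation, making an idle
step for every leading zero.

For an input word $\gamma$ of length $l\ge 1$ take $n=r^{l-1}[\gamma]$.
Then $n_l=[\gamma]$ and $|\gamma|\le Kl+1$. Hence $n\in E$ if and only
if $\gamma$ is accepted.
\end{proof}

\subsection{The orbit of a point}

\begin{proposition}
\label{pr:orbit}
There exist a forest recursion on the free group $\langle s, x\rangle$
over an alphabet $Y$, in which both generators occur as labels, an
element $g\in\langle s, x\rangle$, and a letter $o\in Y$ such that the
following holds for $w=ooo\ldots$.
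\begin{enumerate}
\item If $n\in E$, then $x^{rn}(w)=g^{-3k}(w)$ for some $k\in\Z$.
\item If $n\notin E$, then $x^{rn}(w)$ is not in the $\langle
g\rangle$-orbit of $w$.
\item For all $n$ and $l$ there is $k$ such that $x^{rn}(w)$ and
$g^{-3k}(w)$ have the same first $l$ letters.
\end{enumerate}
\end{proposition}

\begin{proof}
The alphabet $Y$ will be a disjoint union of copies of $\{0, \ldots,
r-1\}$, called \emph{circles}. Every circle has a sign $\pm 1$, which
is also the sign of its letters. On a circle of sign $\varepsilon$ we
put
\[x\cdot i=(i+1)\cdot 1\quad\text{for $i<r-1$},\qquad
x\cdot(r-1)=0\cdot x^{\varepsilon}.\]
Then $x^{rM}\cdot y=y\cdot x^{\varepsilon M}$ for every letter $y$ of
sign $\varepsilon$. One circle of sign $+1$ is distinguished. From now
on $0, \ldots, r-1$ denote its letters, and $o=0$. The other circles
are called auxiliary.

The generator $s$ will have one non-trivial cycle, and blank loops at
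all other letters. The cycle passes through $0, 1, \ldots, r-1$ in
this order, with auxiliary letters inserted between them, one from
each auxiliary circle. Let $I_i$ be the part of the cycle that begins
right after $i$ and ends at $i+1$ (at $0$, if $i=r-1$). Put
\[\phi_0=r^{K+1},\qquad \sigma_0=\sigma_r=\phi_r=0,\qquad
\phi_i=\phi(i),\quad\sigma_i=\sigma(i)\quad\text{for $0<i<r$.}\]
Insert auxiliary letters so that the sum of the signs in $I_i$ is
$\phi_i-\phi_{i+1}$. Then add to $I_0$ one, two, or three more pairs
of auxiliary letters of opposite signs, so that the length $N$ of the
cycle is divisible by $3$. The letter $s(0)$ is then auxiliary. Label
the arrow of the cycle leaving $0$ by $s$, and label the arrow
entering the last letter of $I_i$ by $x^{\sigma_i-\sigma_{i+1}}$. The
other arrows of the cycle are blank.

Take $\|x\|=1$ and $\|s\|>\max_i|\sigma_i-\sigma_{i+1}|$. The tight
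arrows are one arrow in each circle, which is not a loop, and the
arrow labeled by $s$, which joins two different circles. So we have a
forest recursion.

Let $g_l=x^{r^{Kl+1}}s$, and put $g=g_0$. If $s(y)$ has sign
$\varepsilon$, then
\[g_l\cdot y=s(y)\cdot x^{\varepsilon r^{Kl}}s|_y.\]
For $0\le i<r$, let $\tau(i)$ be the number of steps from $i$ to $0$
along the cycle of $s$. We have $\tau(0)=0$, and $1\le\tau(i)\le N-2$
for $i\ne 0$, since $s(0)$ is auxiliary. Adding up the exponents along
the cycle, we get
\[g_l^{\tau(i)}\cdot i=o\cdot x^{\sigma(i)+\phi(i)r^{Kl}},\qquad
g_l^N\cdot o=o\cdot g_{l+1}.\]
We also have $x^{n_l}\cdot o=i_l\cdot x^{\lfloor n_l/r\rfloor}$. It
follows that $g_l^kx^{n_l}$ fixes the letter $o$ if and only if
$k=\tau(i_l)+Nk'$ for some $k'\in\Z$. In that case,
by~\eqref{eq:queue},
\[g_l^kx^{n_l}\cdot o=o\cdot g_{l+1}^{k'}x^{n_{l+1}}.\]
By induction, $g^kx^{rn}$ fixes the word $o^l$ if and only if
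\begin{equation}
\label{eq:digits}
k\equiv\sum_{j=0}^{l-1}\tau(i_j)N^j\pmod{N^l}.
\end{equation}

Since $i_0=0$ and $3$ divides $N$, every solution of~\eqref{eq:digits}
with $l\ge 1$ is divisible by $3$. This proves~(3). The $N$-adic
digits of an integer are either eventually $0$ or eventually $N-1$,
and $\tau$ does not take the value $N-1$. Hence the
congruences~\eqref{eq:digits} have a common integer solution if and
only if $i_j=0$ for all large $j$. Now~(1) and~(2) follow from
Lemma~\ref{lem:queue}.
\end{proof}

\subsection{The orbit of a group element}

We will now mark the point $w$ by a group element, so that moving the
point corresponds to conjugating the element.

Let $Q$ be the free group $\langle s, x, b\rangle$, and let
$A=Y\times\{0, 1\}$. Define a recursion on $Q$ over $A$ by
\begin{gather*}
t\cdot(y, j)=(t(y), j)\cdot t|_y\qquad\text{for $t\in\{s, x\}$},\\
b\cdot(o, 0)=(o, 1)\cdot 1,\qquad b\cdot(o, 1)=(o, 0)\cdot b,
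\end{gather*}
all other arrows of type $b$ being blank loops. Put $\|b\|=1$. The
tight arrows form two copies of the previous forest joined by one
edge. So this is a forest recursion, and every generator occurs in it
as a label. Denote its faithful quotient by $\overline Q$, and put
\[c_n=x^{rn}bx^{-rn}.\]

\begin{proposition}
\label{pr:lamp}
The following holds in $\overline Q$.
\begin{enumerate}
\item If $n\in E$, then $c_n=g^{-3k}bg^{3k}$ for some $k\in\Z$.
\item If $n\notin E$, then there is a homomorphism $\chi:\langle g, b,
c_n\rangle\arr\Z$ such that $\chi(b)=1$ and $\chi(c_n)=0$.
\item For all $n$ and $l$ there is $k$ such that $c_n$ and
$g^{-3k}bg^{3k}$ act on $A^l$ in the same way.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $A^\omega$ with $Y^\omega\times\Z_2$, where $\Z_2$ is the
group of dyadic integers. For $\eta\in Y^\omega$ define a
transformation $b_\eta$ of pairs $(\xi, z)$ as follows. It does not
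change $\xi$. If $\xi=\eta$, it adds $1$ to $z$. If the longest common
beginning of $\xi$ and $\eta$ has length $l<\infty$, it adds $1$
modulo $2^l$ to the number formed by the first $l$ digits of $z$, and
keeps the other digits.

The recursion shows that $b$ acts as $b_w$. Elements $h\in\langle s,
x\rangle$ act only on $\xi$ and preserve lengths of common beginnings,
so $hbh^{-1}$ acts as $b_{h(w)}$. The action of $b_\eta$ on $A^l$
depends only on the first $l$ letters of $\eta$. Thus~(1) and~(3)
follow from Proposition~\ref{pr:orbit}.

Every $h\in\overline Q$ acts by a rule $h(\xi, z)=(h(\xi), z+\nu_h(\xi,
z))$, where $\nu_h$ is integer-valued and locally constant in $z$. Let
$\mu_h(\xi)$ be the integral of $\nu_h(\xi, z)$ over the Haar
probability measure on $\Z_2$. (This is a version of the index map for
the full group of the adding machine, see~\cite{gps}.) The maps
induced by $h$ on the fibers $\Z_2$ preserve the measure, so
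\[\mu_{h_1h_2}(\xi)=\mu_{h_1}(h_2(\xi))+\mu_{h_2}(\xi).\]
We have $\mu_s=\mu_x=0$ and $\mu_b(w)=1$. If $\xi\ne w$, and the
longest common beginning of $\xi$ and $w$ has length $l$, then
$\nu_b(\xi, z)$ equals $1-2^l$ on a set of measure $2^{-l}$ and equals
$1$ elsewhere. Hence $\mu_b(\xi)=0$. It follows that all functions
$\mu_h$ are integer-valued and finitely supported, and that
$\mu_{c_n}$ is the indicator of the point $x^{rn}(w)$.

The $\langle g\rangle$-orbit $O$ of $w$ is invariant under $\langle g,
b, c_n\rangle$, since $b$ and $c_n$ act trivially on $Y^\omega$.
Therefore $\chi(h)=\sum_{\xi\in O}\mu_h(\xi)$ is a homomorphism on
this group. We have $\chi(b)=1$. If $n\notin E$, then $x^{rn}(w)\notin
O$, so $\chi(c_n)=0$.
\end{proof}

\section{A family of expanding maps}

\subsection{Definition}
\label{ss:definition}

Let $F=Q*\langle a, e, u\rangle$ be the free group of rank six. Put
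$p=|A|+10$, and let
\[X=A_1\sqcup A_2\sqcup B_1\sqcup B_2\sqcup C_1\sqcup C_2\sqcup D.\]
Here $A_i$ are copies of $A$, the sets $B_i$ are copies of
$\Z/3\Z\times\Z/3\Z$, each $C_i$ has three letters, and
$D=\{d_j\;:\;j\in\Z/p\Z\}$. We call these seven sets \emph{blocks}.

For every $c\in Q$ we define a recursion $\Phi_c$ on $F$ over $X$ by
the following rules. All arrows not mentioned in them are blank loops.

\begin{itemize}
\item[(\textbf{A})] On each $A_i$ the generators $s, x, b$ act by the
recursion on $Q$.

\item[(\textbf{B})] On each $B_i$ we put
\[a\cdot(j, z)=\begin{cases}(j, z+1)\cdot a & \text{if $z=j$,}\\
(j, z+1)\cdot 1 & \text{if $z\ne j$,}\end{cases}\qquad
e\cdot(j, z)=\begin{cases}(0, z)\cdot e & \text{if $j=2$,}\\
(j+1, z)\cdot 1 & \text{if $j\ne 2$.}\end{cases}\]

\item[(\textbf{D})] On $D$ we put
\[a\cdot d_0=d_0\cdot g,\qquad a\cdot d_2=d_2\cdot g^{-1},\qquad
e\cdot d_1=d_2\cdot c,\qquad e\cdot d_3=d_4\cdot b^{-1},\]
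and $e\cdot d_j=d_{j+1}\cdot 1$ for $j\ne 1, 3$.

\item[(\textbf{U})] The generator $u$ has two non-trivial cycles. The
first passes, in some fixed order, through all letters of $A_1$, the
letter $(0, 0)\in B_1$, and the letters $d_3, d_4$, and then through
the three letters of $C_1$. The second passes through all letters of
$A_2$, the letter $(0, 0)\in B_2$, and the letter $d_8$, and then
through the three letters of $C_2$. The arrow from the first to the
second letter of each $C_i$ is labeled by $u$. The other arrows of
these cycles are blank.
\end{itemize}

Let $G_c$ be the faithful quotient of $\Phi_c$. An element of $Q$ acts
on a word over $X$ by changing its longest beginning over $A_1\cup
A_2$ according to the recursion on $Q$, keeping the indices of the
copies. Hence the image of $Q$ in $G_c$ is $\overline Q$, and its
action does not depend on $c$. It follows by induction on the level
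that the action of $F$ on $X^l$ depends only on the action of $c$ on
$A^l$. In particular, $G_c$ depends only on the image of $c$ in
$\overline Q$.

\subsection{The limit space}

\begin{proposition}
\label{pr:limit}
For every $c\in Q$ the recursion $\Phi_c$ is a forest recursion, the
group $G_c$ is self-replicating, and its limit space is the Menger
curve.
\end{proposition}

\begin{proof}
Keep the weights of $s, x, b$, put $\|u\|=1$, and take $\|a\|=\|e\|$
greater than $\|g\|$, $\|b\|$, and $\|c\|$. Then no label is heavier
than the type of its arrow, and every tight arrow has both ends in one
block. There are no tight arrows in $D$, there is one in each $C_i$,
and those in $A_i$ form a forest. The tight arrows in $B_i$ form the
two disjoint simple paths
\[(2, 1)\overset{e}{-}(0, 1)\overset{a}{-}(0, 0)\overset{e}{-}(2,
0)\overset{a}{-}(2, 2)\overset{e}{-}(0, 2),\qquad(1,
1)\overset{a}{-}(1, 2).\]
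So $\Phi_c$ is a forest recursion.

Let us check the conditions of Proposition~\ref{pr:menger}. Let $Z_i$
be the union of $B_i$ and the $i$th cycle of $u$. Each of these two
sets is connected by its blank arrows, and they share a letter. This
gives condition~(1). The generators $s, x, b$ occur as labels in
$A_i$, the generators $a, e$ in $B_i$, and $u$ in $C_i$. This gives
condition~(2). Blank arrows of type $e$ connect $d_2$ to $d_3$, and
connect $d_4, d_5, \ldots, d_{p-1}, d_0, d_1$ to each other. Since
$d_3, d_4\in Z_1$ and $d_8\in Z_2$, the whole alphabet is connected by
blank arrows.

The only arrows that join a letter of $Z_i$ to a letter outside $Z_i$
are arrows of type $e$ in $D$. The remaining letters of $D$ are moved
only by $e$, and $d_8$ is at distance at least four from $d_3$ and
from $d_4$ in the cycle $D$. So a word mapping a letter of $Z_1$ to a
letter of $Z_2$ has at least four letters $e^{\pm 1}$.

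On the other hand, passing to a section does not increase the number
of letters $e^{\pm 1}$. As long as this number is at least four,
inequality~\eqref{eq:weight} is strict, because a non-backtracking
path of tight arrows has at most three arrows of type $e$. Hence
elements of the nucleus have at most three letters $e^{\pm 1}$, which
gives condition~(3).
\end{proof}

\subsection{The twist}

\begin{proposition}
\label{pr:twist}
For every $c\in Q$ the self-similar groups $G_c$ and
$G_{g^{-3}cg^3}$ are equivalent.
\end{proposition}

\begin{proof}
We rewrite $\Phi_c$, replacing the generator $e$ by $e'=ea^3$, and
replacing some of the letters by
\[(j, z)'=(j, z)\cdot a^j\quad\text{for $j=0, 1, 2$},\qquad
d_1'=d_1\cdot g^3,\qquad d_2'=d_2\cdot g^3.\]
The other generators and letters are kept.

All arrows of types $s, x, b, u$ at the changed letters are blank
loops, and $e$ does not occur in the labels of arrows of these types.
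So the rules~(\textbf{A}) and~(\textbf{U}) are not affected. The rules
for $a$ are not affected either, since $a$ preserves the coordinate
$j$ in $B_i$ and fixes $D$ pointwise, and its labels commute with the
respective factors $a^j$ and $g^3$. Both $e$ and $e'$ have blank loops
on $A_i$ and $C_i$.

On $B_i$ we have $a^3\cdot(j, z)=(j, z)\cdot a$. Therefore,
\begin{align*}
e'\cdot(j, z)'&=(j+1, z)\cdot a^{j+1}=(j+1, z)'\cdot 1\qquad\text{for
$j=0, 1$},\\
e'\cdot(2, z)'&=(0, z)\cdot ea^3=(0, z)'\cdot e'.
\end{align*}
This is the rule~(\textbf{B}). On $D$ we get
\begin{align*}
e'\cdot d_0&=d_1\cdot g^3=d_1'\cdot 1,\\
e'\cdot d_1'&=d_2\cdot cg^3=d_2'\cdot g^{-3}cg^3,\\
e'\cdot d_2'&=d_3\cdot g^{-3}g^3=d_3\cdot 1,
\end{align*}
and $e'\cdot d_j=e\cdot d_j$ for the remaining letters. This is the
rule~(\textbf{D}) with $g^{-3}cg^3$ in place of $c$. So the rewritten
recursion is $\Phi_{g^{-3}cg^3}$.
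\end{proof}

\subsection{An invariant}

Let $h$ be an element of a self-similar group over $X$. Suppose that a
cycle of the permutation $h:X\arr X$ has length $k$ and contains a
letter $y$. The \emph{return} of the cycle is the conjugacy class of
$h^k|_y$.

These notions depend only on the biset. Indeed, $X$ is the set of its
right orbits, and the return is the class of the element $h'$ defined
by $h^k\cdot\xi=\xi\cdot h'$, where $\xi$ is any element of a right
orbit belonging to the cycle. Consequently, the lengths and returns of
the cycles of $h$ do not change when $h$ is conjugated, and the
following property is preserved by equivalences of self-similar
groups.

\begin{defi}
A self-similar group has \emph{property \textup{(P)}} if it contains
an element $h$ which has a cycle of length $3$ whose return is the
class of $h$, and a cycle of length $p$ whose return is trivial.
\end{defi}

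\begin{proposition}
\label{pr:invariant}
The group $G_b$ has property \textup{(P)}. If there is a homomorphism
$\chi$ from the subgroup $\langle g, b, c\rangle\le\overline Q$ to $\Z$
such that $\chi(b)\ne\chi(c)$, then $G_c$ does not have property
\textup{(P)}.
\end{proposition}

\begin{proof}
The cycles of $e$ in $B_1$ have length $3$ and return $e$. The cycle
$D$ of $e$ has length $p$ and return $b^{-1}c$. This proves the first
statement.

Suppose that an element of $G_c$ satisfies the conditions of
property~(P). Among all words $h\in F$ whose images in $G_c$ are
conjugate to this element, choose one with the smallest number $k$ of
letters $u^{\pm 1}$. Let us show that $k=0$.

Take a letter $y$ in the cycle of length $3$ of $h$ given by~(P). The
path of the word $hhh$ starting at $y$ is closed and has $3k$ arrows
of type $u$. The product of its labels is conjugate to $h$ in $G_c$.
Delete from the graph and from this path all loops at the letters of
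$C_1\cup C_2$; they are blank. Then cancel all backtracking in the
closed path, including backtracking at its basepoint. The product of
the labels changes only by a conjugation.

The letters of $C_i$ have valence two in the smaller graph. So the new
path can pass the arrow of $C_i$ labeled by $u$ only as a part of a
passage through all four arrows incident to $C_i$. These four arrows
have type $u$, and different passages do not overlap. No other label
involves $u$. Hence the product of the labels has at most $3k/4$
letters $u^{\pm 1}$. By the choice of $h$, we get $k=0$.

Thus $h\in Q*\langle a, e\rangle$, and $h$ leaves every block
invariant. All blocks except for $D$ have fewer than $p$ letters, so
the cycle of length $p$ given by~(P) is $D$. Let $m_e$ and $m_a$ be
the exponent sums of $e$ and $a$ in $h$. The element $h$ acts on $D$
as the rotation by $m_e$, so $m_e\ne 0$.

All labels of arrows inside $D$ belong to $\langle g, b, c\rangle$,
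and the arrows of types $s, x, b$ there are blank. In the path of the
word $h^p$ starting at $d_0$, the $p$ copies of $h$ start at each
letter of $D$ once. Hence the $p$ copies of any given letter of $h$
pass each arrow of the corresponding type in $D$ exactly once. It
follows that
\[\chi\bigl(h^p|_{d_0}\bigr)=m_e\bigl(\chi(c)-\chi(b)\bigr)+
m_a\bigl(\chi(g)-\chi(g)\bigr)\ne 0.\]
So $h^p|_{d_0}$ is non-trivial in $\overline Q\le G_c$, which
contradicts the triviality of the return.
\end{proof}

\section{The conjugacy and isomorphism problems}

\subsection{Proof of Theorem~\ref{th:main}}

Write $G_n$ for $G_{c_n}$, and put $f_n=f_{G_n}$. Note that $c_0=b$.
By Proposition~\ref{pr:limit}, Lemma~\ref{lem:forest}, and
Theorem~\ref{th:known}, the map $f_n$ is an expanding self-covering of
degree $|X|$ of the Menger curve, and its iterated monodromy group is
equivalent to $G_n$.

The recursion $\Phi_{c_n}$ and the weights are computable from $n$.
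The elements of $F$ of weight less than $|X|\max\|t\|$ form a finite
set closed under taking sections. This set is a finite automaton
generating $G_n$, and it contains the nucleus, by
Lemma~\ref{lem:forest}. We can identify the states that act on $X^*$
in the same way, by the usual minimization of automata. The nucleus of
$G_n$ then consists of the states that are ends of arbitrarily long
sequences of transitions, so it is computable too.

If $n\in E$, then $c_n=g^{-3k}bg^{3k}$ in $\overline Q$, by
Proposition~\ref{pr:lamp}. Applying Proposition~\ref{pr:twist} $|k|$
times, we see that $G_n$ is equivalent to $G_0$. If $n\notin E$, then
Propositions~\ref{pr:lamp} and~\ref{pr:invariant} show that $G_0$ has
property~(P), while $G_n$ does not. So in this case the groups are not
equivalent.

By Theorem~\ref{th:known}, the map $f_n$ is topologically conjugate to
$f_0$ if and only if $n\in E$. This set is $\Sigma_1$-complete by
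Lemma~\ref{lem:queue}.\qed

\subsection{Proof of Corollary~\ref{cor:groups}}

The proof of~\cite[Theorem~5.9]{nek:fp} gives an explicit finite
presentation of $\V_G$. It is written in terms of a finite
presentation of the Higman-Thompson group $\V_X$, the nucleus of $G$
with its transitions, and the relations of length at most three
between elements of the nucleus. For $G=G_n$ all these data are
computable. By Theorem~\ref{th:known}, the groups $\V_{G_n}$ and
$\V_{G_0}$ are isomorphic if and only if $n\in E$. This proves the
first statement.

Let $G=G_n$. The group $\V_G'$ is simple,
by~\cite[Theorem~4.7]{nek:fp}. By~\cite[Theorem~4.8]{nek:fp}, the
group $\V_G/\V_G'$ is a quotient of $\Z/2\Z\oplus G/G'$ in which every
$t\in G$ equals $\sum_{y\in X}t|_y$ modulo the image of $\Z/2\Z$. In
the abelianization of $F$ these sums for $t=s, x, b, a, e, u$ are
equal to
\[4s,\quad 4\theta x,\quad 2b,\quad 6a,\quad 6e,\quad 2u,\]
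respectively, where $\theta$ is the sum of the signs of the circles of
$Y$. None of the coefficients is $1$, so $\V_G/\V_G'$ is finite. The
Reidemeister-Schreier process therefore computes a finite presentation
of $\V_G'$.

It remains to show that $\V_{G_n}'\cong\V_{G_0}'$ implies
$\V_{G_n}\cong\V_{G_0}$. Both commutator subgroups contain $\V_X'$. So
for every cylinder, their elements supported in it act on it with
dense orbits. By Rubin's theorem~\cite{rubin}, in the form
of~\cite[Corollary~7.3]{nek:fp}, any isomorphism between two such
groups is induced by a homeomorphism of $X^\omega$. It is therefore
enough to check that $\V_G$ is the group of all homeomorphisms that
locally coincide with elements of $\V_G'$.

Such homeomorphisms belong to $\V_G$ by definition. Conversely, $\V_G$
is generated modulo $\V_G'$ by a transposition of two small cylinders
and by the elements that act as an element of $G$ on one proper
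cylinder and trivially outside it. Each of these generators is
conjugate to an element supported in any prescribed cylinder. Hence
every element of $\V_G$ can be turned into an element of $\V_G'$ by
changing it only on a cylinder disjoint from any given point.\qed

\subsection{The upper bound and finite levels}

\begin{proposition}
\label{pr:re}
There is an algorithm which takes two finite automata generating
contracting regular self-replicating groups $G$ and $H$, and halts if
and only if $f_G$ and $f_H$ are topologically conjugate.
\end{proposition}

\begin{proof}
Let $S$ be the set of states and $X$ the alphabet of the first
automaton. A recursion determines its faithful quotient. So $G$ and
$H$ are equivalent if and only if there are generators $(t')_{t\in S}$
of $H$, and a transversal $(y')_{y\in X}$ of the right orbits in the
biset of $H$, such that
\[t'\cdot y'=t(y)'\cdot(t|_y)'\qquad\text{for all $t\in S$, $y\in X$.}\]
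The word problem in $H$ is solvable. We can therefore search for such
data, together with expressions of the given generators of $H$ as
words in the elements $t'$. Now apply Theorem~\ref{th:known}.
\end{proof}

\begin{proposition}
\label{pr:profinite}
The closures of all groups $G_n$ in the automorphism group of the tree
$X^*$ are conjugate.
\end{proposition}

\begin{proof}
Fix $n$ and $l$. By Proposition~\ref{pr:lamp} and
Subsection~\ref{ss:definition}, there is $k$ such that $G_n$ and
$G_{g^{-3k}bg^{3k}}$ induce the same permutation group on $X^l$. The
second group is equivalent to $G_0$, by Proposition~\ref{pr:twist}.
Hence some automorphism of $X^*$ conjugates the permutation group
induced on $X^l$ by $G_n$ to the one induced by $G_0$. The sets of
such automorphisms are compact and decrease with $l$. Any element of
their intersection conjugates the closures.
\end{proof}

\end{document}
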